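\documentstyle[aps,prl]{revtex}
\newcommand{\avg}[1]{\langle{#1}\rangle}
\newcommand{\req}[1]{(\ref{#1})}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\beqar}{\begin{eqnarray}}
\newcommand{\eeqar}{\end{eqnarray}}
\newcommand{\dd}{{\rm d}}
\begin{document}
\title{Upper critical dimension of the anisotropic Bak-Sneppen model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study avalanches of the anisotropic Bak-Sneppen model in dimensions $d\ge2$, with $M\ge1$ variables per site. The exact equation that gives $\gamma=2$ in one dimension is the extreme case of an inequality valid for all $d$, which yields $1\le\gamma\le2$. For every $M$ we prove that $\gamma\ge7/6$ in $d=2$, and that the mean-field law fails at least logarithmically in $d=3$. For $d\ge4$ we derive an exact second-order equation for the mean activity. It gives $\gamma=\beta=\mu=1$ and $\tau=3/2$ for all but finitely many pairs $(d,M)$. This covers the original model, $M=1$, in high dimensions, and shows that the upper critical dimension is three for all large $M$. No scaling assumption is used.
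\end{abstract}
\pacs{05.65.+b, 64.60.av, 64.60.F-}

The Bak-Sneppen (BS) model \cite{bs} is a standard example of self-organized criticality driven by extremal dynamics. Its avalanches are nested and obey exact equations \cite{PMB,master}, yet very few of its exponents are known exactly. Maslov, De Los Rios, Marsili and Zhang \cite{MDMZ} found one of them: in the one-dimensional anisotropic model the mean avalanche duration diverges with exponent $\gamma=2$. H\'enard \cite{H1} recently made their calculation rigorous and added lower bounds on the critical tail. Both works use the fact that a one-dimensional avalanche covers an interval.

For $d>1$, Ref.~\cite{MDMZ} gave Monte Carlo estimates in $d=2$ and an equation that needs an unknown exponent as input. Head and Rodgers \cite{HR} left open the question of where the anisotropic exponents become mean-field. For the isotropic model, H\'enard \cite{H2} has proved that the transition is sharp in every dimension. Simulations of that model have placed its upper critical dimension at eight \cite{DMV} and later at four \cite{BP2}.

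In this work we treat the $d$-dimensional anisotropic model of Ref.~\cite{MDMZ} together with its multi-trait version \cite{BP1,HR}. Each site of ${\bf Z}^d$ carries $M$ variables. In one step the smallest variable, located at some site $x$, is redrawn. So is one uniformly chosen variable at each of the sites $x+e_1,\ldots,x+e_d$. New values are independent and exponential with mean one. The model of Ref.~\cite{MDMZ} is the case $M=1$.

An $f$-avalanche starts with a forced step at a variable of the origin, its root, all other variables being above $f$. It ends when no variable is below $f$. Let $S$ be its number of steps, $A$ the set of variables it redraws, and $V=|A|\le1+dS$. We write
\[
\chi=\avg{S},\qquad m=\avg{V},\qquad f_c=\sup\{f:m<\infty\},\qquad \Delta=f_c-f,
\]
and let $p_\infty(f)$ be the probability that the avalanche never ends. The exponents are defined by $\chi\sim\Delta^{-\gamma}$ and $p_\infty\sim(f-f_c)^\beta$, and at $f_c$ by $P(S>s)\sim s^{1-\tau}$ and $V\sim S^\mu$. The letters $c,C$ denote positive constants, and $\asymp$ means that a ratio lies between two such constants. Our results are the following.

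{\em i)} For all $d$ and $M$, $p_\infty>0$ above $f_c$, while below $f_c$
\beq
\frac1\Delta\le m\le1+\frac2\Delta,\qquad
\frac{f_c}{\Delta}\le\chi\le e^f\frac{f_c^2}{\Delta^2}.
\label{res1}
\eeq

{\em ii)} For all $M$ and small $\Delta$,
\beq
\chi\ge c\,\Delta^{-7/6}\quad(d=2),\qquad
\chi\ge c\,\Delta^{-1}|\ln\Delta|^{1/4}\quad(d=3).
\label{res2}
\eeq

{\em iii)} There is an absolute constant $K$ with the following property. If $d\ge4$ and $Md^{1/4}\ge K$, then $\chi\Delta$ has a finite positive limit at $f_c$, and for large $s$ and small $\epsilon$
\beq
P_{f_c}(S>s)\asymp P_{f_c}(V>s)\asymp s^{-1/2},\qquad
p_\infty(f_c+\epsilon)\asymp\epsilon .
\label{res3}
\eeq

Result {\em i)} adapts the method of Ref.~\cite{H2}, with a constant that is optimal for directed rules. The main results are {\em ii)} and {\em iii)}. The dimension three that separates them is the one known for directed sandpiles \cite{DR}.

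We first recall the avalanche hierarchy of Ref.~\cite{master}, made rigorous in Refs.~\cite{MZ,H1,H2}. When an $f$-avalanche ends, all that is known about the current values in $A$ is that they exceed $f$. Their excesses over $f$ are therefore independent exponential variables. If the threshold is raised by $\dd f$, each of them is crossed with probability $\dd f$. It then starts an independent $f$-avalanche, which we call a graft.

Label the variables by the group ${\bf Z}^d\times{\bf Z}_M$. The law of $A$ is invariant under permutations of the labels at any site other than the origin. A graft at $y\in A$ thus acts as
\[
A\to A\cup(y+A'),\qquad S\to S+S',
\]
where $(A',S')$ is an independent copy of $(A,S)$. Equivalently, every variable carries a rate-one Poisson process of grafts in the parameter $f$, and a graft is used if its variable already belongs to $A$.

Call $n(x)=x_1+\cdots+x_d$ the layer of $x$. A step never affects earlier layers, so the dynamics in the first $n$ layers is autonomous and involves finitely many variables. We apply the construction to these finite systems and let $n\to\infty$. This defines $A$ for every $f$, and $A$ is infinite exactly when the avalanche never ends. Sums over $x$ below are likewise obtained as monotone limits.

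Let $a(x)$ be the number of variables of $A$ at site $x$. Put $\rho=\avg{a}=\delta+b$, where $\delta$ is the unit mass at the origin, and $R(y,x)=\avg{a(y)a(x)}$. Let $G(x)$ be the mean number of steps made at $x$. With $*$ denoting convolution on ${\bf Z}^d$, the hierarchy gives
\beqar
\partial_fG&=&\rho*G,\qquad \partial_fb=\rho*b-O,\label{hier}\\
O(x)&=&\frac1M\sum_yR(y,x)\,b(x-y).\label{overlap}
\eeqar
At $f=0$ we have $G=\delta$ and $b=E\equiv\sum_i\delta_{e_i}$. The term $O$ is the overlap: it counts non-root variables of a graft that were already in $A$. All these functions are invariant under permutations of the axes. With $\bar b=m-1$ and $I=\sum_xO(x)$, summation gives
\beq
\partial_f\chi=m\chi,\qquad \partial_f\bar b=m\bar b-I,\qquad
\partial_f(\bar b/\chi)=-I/\chi .
\label{means}
\eeq
The bound $\partial_f\bar b\le m\bar b$ also holds for the sums truncated at any layer. Hence a finite $m$ stays finite when $f$ is raised slightly. It follows that $f_c>0$ and that $m$ diverges at $f_c$.

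To prove {\em i)} we bound the overlap by ordering the variables, as in Ref.~\cite{H2}. Take two finite avalanches with $V=\alpha+1$ and $V'=\alpha'+1$, and let
\[
N(A,A')=\sum_{y\in A}|(y+A')\setminus A| .
\]
List $A$ as $x_0,\ldots,x_\alpha$ in order of nondecreasing layer. If $x_j=y+y'$ with $y\in A$ and $y'\in A'\setminus\{0\}$, then $y$ precedes $x_j$. There are at most $\min(j,\alpha')$ such pairs, so
\[
N(A,A')\ge(\alpha+1)\alpha'-\sum_{j=1}^\alpha\min(j,\alpha').
\]
This sum and the one with $\alpha$ and $\alpha'$ exchanged add up to $\alpha\alpha'+\min(\alpha,\alpha')$. Therefore
\beq
N(A,A')+N(A',A)\ge VV'-\min(V,V')\ge\alpha\alpha' .
\label{rank}
\eeq
Since $\partial_fm=\avg{N}$, we obtain
\beq
\partial_fm\ge\frac{m^2-\avg{\min(V,V')}}2 .
\label{ineq}
\eeq
For $d=M=1$ equality holds, and this is Eq.~(6) of Ref.~\cite{MDMZ}. In general $m\bar b/2\le\partial_fm\le m\bar b$. Hence $f_c$ is finite, and integration from $f$ to $f_c$ gives
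\beq
\Delta/2\le\ln(m/\bar b)\le\Delta .
\label{log}
\eeq
As $1/m\le\ln(m/\bar b)\le1/\bar b$, this is the first half of \req{res1}. The second half follows from $\ln\chi=\int_0^fm$.

Next let $u(f,h)=1-\avg{e^{-h\alpha}}$ for $h>0$, with $\alpha=\infty$ allowed. This function is locally Lipschitz, because $Ve^{-h\alpha}$ is bounded. A graft that brings $l\le\alpha'$ new variables lowers $e^{-h\alpha}$ by at least $hl\,e^{-h(\alpha+\alpha')}$. Dropping infinite grafts and using \req{rank}, we find
\[
\partial_fu\ge\frac h2(\partial_hu)^2=\frac18(\partial_\theta u)^2,\qquad\theta=\sqrt h .
\]
Let $\theta$ fall linearly from $\sqrt h$ to zero while $f$ increases by $\epsilon$. Along this line the derivative of $u$ is at least $\min_p(p^2/8-p\sqrt h/\epsilon)=-2h/\epsilon^2$. Thus
\beq
p_\infty(f+\epsilon)\ge u(f,h)-2h/\epsilon .
\label{HJ}
\eeq
At $f_c$ the ratio $u/h$ diverges as $h\to0$, so the right side is positive for small $h$. This completes {\em i)}.

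Both remaining results use a comparison between two thresholds. It is an instance of the relative entropy method of Dewan and Muirhead \cite{DM}, in the form used for percolation by Hutchcroft \cite{Hut}. Divide each number drawn in an $f$-avalanche by $f$, and replace it by one if it exceeds one. The avalanche is a function of these numbers and of the label choices, and the function does not depend on $f$. For $f_1<f_2$, the relative entropy of one such number at $f_1$ with respect to $f_2$ is
\[
(1-e^{-f_1})\left(\frac{f_2}{f_1}-1-\ln\frac{f_2}{f_1}\right)\le\frac{(f_2-f_1)^2}{2f_1}.
\]
An avalanche draws $(d+1)S$ numbers. For $f_1<f_c$, Wald's identity shows that its total relative entropy ${\cal K}$ is $(d+1)\chi(f_1)$ times this quantity. Relative entropy bounds the squared Hellinger distance, so any observable $0\le F\le1$ obeys $(\avg{F}_{f_2}^{1/2}-\avg{F}_{f_1}^{1/2})^2\le{\cal K}$. Consequently
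\beq
\avg{F}_{f_2}\le2\avg{F}_{f_1}+(d+1)\,\chi(f_1)\frac{(f_2-f_1)^2}{f_1}.
\label{entropy}
\eeq

We also need upper bounds on the extent of an avalanche. Let $x_\perp$ be the component of $x$ orthogonal to the diagonal $(1,\ldots,1)$. Define
\[
w(x)=n(x)+|x_\perp|^2,\qquad [F]_j=\sum_xw(x)^jF(x).
\]
We have $w(x+y)=w(x)+w(y)+2x_\perp\cdot y_\perp$. Terms linear in $x_\perp$ vanish when summed against a permutation-invariant function. For nonnegative invariant $F,F'$ on the positive orthant this gives
\beqar
{[F*F']}_1&=&[F]_1[F']_0+[F]_0[F']_1,\nonumber\\
{[F*F']}_2&\le&[F]_2[F']_0+[F]_0[F']_2+6[F]_1[F']_1 .
\label{conv}
\eeqar
By \req{hier}, $\partial_f[b]_1\le2m[b]_1$. Since $[E]_1\le2d$,
\beq
[b]_1\le2d\chi^2 .
\label{trans}
\eeq

Along the diagonal there is a better bound,
\beq
\sum_xn(x)\rho(x)\le m\chi .
\label{long}
\eeq
To prove it, fix $f<f_c$. For $g\le f$ take the part of the $g$-avalanche that lies beyond layer $n$, and let it grow by the grafts with thresholds in $(g,f]$. Let $\psi_n(g)\le m(f)$ be the mean size of the resulting set. Note that $\psi_n(0)=0$ for $n\ge1$.

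Each variable of this set descends from the initial step, or from a graft that is rooted in a layer $j\le n$ and reaches beyond layer $n$. If that graft has threshold $g'$, its part beyond layer $n$ grows into a set of mean size $\psi_{n-j}(g')$. Writing $\rho_j$ for the sum of $\rho$ over layer $j$, we get
\[
\psi_n(g)\le\psi_n(0)+\int_0^g\sum_{j=0}^n\rho_j(g')\,\psi_{n-j}(g')\,\dd g' .
\]
Summing over $n$ and applying Gronwall's inequality gives $\sum_n\psi_n(g)\le m(f)\chi(g)$. At $g=f$ this is \req{long}.

We can now prove {\em ii)}. The idea is that avalanches have a large volume but are confined to a small region. Apply \req{entropy} to $F=\min(V,V_0)/V_0$, with $f_2=f$, $f_1=f_c-16\Delta$ and $\Delta$ small. By \req{res1}, $m(f_1)\le m/4$ and $\Delta\le4/m$. Hence
\[
\avg{\min(V,V_0)}\le m/2+CV_0\chi/m^2 .
\]
Choose $V_0=c\,m^3/\chi$ with $c$ small enough that the right side is at most $5m/8$.

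Let $\Lambda$ be the set of variables at sites with $0\le n\le L\chi$ and $|x_\perp|^2\le L\chi^2/m$. By \req{trans} and \req{long}, the mean number of variables of $A$ outside $\Lambda$ is at most $(1+2d)m/L$. We fix $L$ so that this is at most $m/8$. Then $V_\Lambda=|A\cap\Lambda|$ satisfies
\beq
\avg{(V_\Lambda-V_0)_+}\ge m/4 .
\label{big}
\eeq
On the other hand, $\chi^2/m\ge1/(d+1)$, so counting lattice points gives
\beq
|\Lambda|\le|\Lambda+\Lambda|\le C\chi^d\,m^{-(d-1)/2}.
\label{box}
\eeq
Equation \req{big} forces $V_0<|\Lambda|$, that is, $\chi^{d+1}\ge c\,m^{(d+5)/2}$. For $d=2$ this reads $\chi\ge c\,m^{7/6}$, which is the first bound in \req{res2}.

For $d=3$ the same inequality gives only $\chi\ge cm$, and we must add up the overlap from all scales. Put $f_j=f_c-2^{-j}$ with $j$ large. By \req{res1} and \req{means}, $m$ and $\chi$ change by bounded factors on $[f_j,f_{j+1}]$. Use the box $\Lambda$ of threshold $f_{j+1}$, with $L$ so large that the mean number of variables outside it is at most $m(f_j)/8$ on the whole interval. Then \req{big} holds at $f_j$. Moreover, each graft in the interval puts on average at least $m(f_j)/2\ge2^{j-1}$ non-root variables in the corresponding translate of $\Lambda$.

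Condition on the set $A$ at $f_j$. For a variable $x$, count the grafts in the interval that are rooted in this set and contain $x$ as a non-root variable. Their number is Poisson, with some mean $\lambda_x$. The interval has length $2^{-j-1}$, so
\[
\sum_{x\in\Lambda+\Lambda}\lambda_x\ge V_\Lambda/4 .
\]
All but the first of these grafts find $x$ already covered. Thus $x$ contributes at least $\varphi(\lambda_x)=\lambda_x-1+e^{-\lambda_x}$ to the mean overlap. The function $\varphi$ is convex and increasing, and $\varphi(\lambda)\ge\lambda^2/3$ for $\lambda\le1$. Also $\avg{V_\Lambda^2}\ge V_0m/4$ by \req{big}. Jensen's inequality and \req{box} therefore give
\beq
\int_{f_j}^{f_{j+1}}I\,\dd f\ge\frac{\avg{V_\Lambda^2}}{48\,|\Lambda+\Lambda|}\ge c\,\frac{m^5}{\chi^4}.
\eeq
Let $t_j$ be the value of $\bar b/\chi$ at $f_j$. The last equation of \req{means} now yields $t_{j+1}\le t_j-ct_j^5$, and so $t_{j+1}^{-4}\ge t_j^{-4}+4c$. Hence $t_j\le Cj^{-1/4}$, which is the second bound in \req{res2}.

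We turn to {\em iii)}, where the overlap has to be bounded from above. Let $d\ge4$. Up to Eq.~\req{close} all constants are independent of $d$ and $M$. The accumulated overlap is measured by
\beq
Y(f)=\int_0^f\frac{I+[O]_1/\chi}{\bar b}\,\dd g .
\eeq
This function is finite and continuous below $f_c$, because $O\le\rho*b$. We will show that, for a small absolute constant $y_0$, the assumption $Y(f)\le y_0$ implies $Y(f)\le C/(Md^{1/4})$. Continuity arguments of this kind are standard in the lace expansion \cite{Slade}. They have recently been combined with differential inequalities in Ref.~\cite{DMPS}. Here the hierarchy supplies an exact equation that takes the place of the expansion.

Assume then that $Y(f)\le y_0<\ln2$. By \req{means}, $\ln(d\chi/\bar b)=\int I/\bar b\le Y$. At all thresholds up to $f$ we therefore have
\beq
d\chi/2\le\bar b\le d\chi .
\label{ratio}
\eeq
Changing variables with $\partial_g\chi=m\chi$ gives the integration rule
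\beq
d\int_0^f\chi^{p+1}\,\dd g\le2\int_1^{\chi(f)}X^{p-1}\,\dd X .
\label{rule}
\eeq
From \req{hier} and \req{conv},
\[
\partial_f\frac{[b]_2}{\chi^2}\le\frac{6[b]_1^2}{\chi^2},\qquad
\partial_f\frac{[G]_1}{\chi}=[b]_1,\qquad
\partial_f\frac{[G]_2}{\chi}\le[b]_2+\frac{6[b]_1[G]_1}{\chi}.
\]
Integrating these in turn with \req{trans} and \req{rule}, we obtain
\beq
[b]_2\le Cd\chi^3,\qquad [G]_1\le4\chi^2,\qquad [G]_2\le C\chi^3 .
\label{moments}
\eeq

Let a hat denote the Fourier transform $\hat F(k)=\sum_xF(x)e^{ik\cdot x}$, with $k\in[-\pi,\pi]^d$. By \req{hier}, $\hat G$ never vanishes, and
\[
\Phi\equiv e^f/\hat G=\exp\left(-\int_0^f\hat b\,\dd g\right).
\]
When $\Phi$ is differentiated twice, the terms in $\hat b^2$ cancel. What remains is linear in $\Phi$:
\beq
\partial_f^2\Phi-\partial_f\Phi=\hat O\,\Phi .
\label{ode}
\eeq
This is exact for all $d$ and $M$. Its initial conditions are $\Phi=1$ and $\partial_f\Phi=-\hat E$, so
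\beq
\Phi=1-(e^f-1)\hat E+\int_0^f(e^{f-g}-1)\,\hat O\,\Phi\,\dd g .
\label{volterra}
\eeq

Put $z=1-\hat E/d$ and $\kappa=d(e^f-1)$. Let $\Phi_0=e^f/\chi$ be the value of $\Phi$ at $k=0$, and let $\Psi=\Phi-\Phi_0$. Subtracting \req{volterra} at $k=0$ gives
\beq
\Psi-\kappa z=\int_0^f(e^{f-g}-1)\left[\hat O\,\Psi+(\hat O-I)\Phi_0\right]\dd g .
\label{diff}
\eeq
Equation \req{log} at $f=0$ says that $1+1/d\le e^{f_c}\le(1+1/d)^2$. Hence $e^f\le2$ and $\kappa\le3$. By \req{res1}, the kernel obeys $e^{f-g}-1\le2(f_c-g)\le4/\bar b(g)$.

To estimate the bracket, let $\bar k$ be the mean of the components of $k$. The inequalities $1-\cos\phi\ge2\phi^2/\pi^2$ and $|\phi-\sin\phi|\le\pi\phi^2/6$, valid for $|\phi|\le\pi$, give
\beq
{\rm Re}\,z\ge\frac{2|k|^2}{\pi^2d},\qquad
|\bar k|\le|{\rm Im}\,z|+\frac{\pi|k|^2}{6d}\le C|z| .
\label{symbol}
\eeq
Now $k\cdot x=\bar kn+k_\perp\cdot x_\perp$. By permutation symmetry, the restriction of $O$ to any layer has zero transverse mean and an isotropic transverse covariance. Therefore
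\[
|\hat O-I|\le|\bar k|\sum_xnO+\frac{|k_\perp|^2}{2(d-1)}\sum_x|x_\perp|^2O\le C|z|\,[O]_1 .
\]
Together with $|\hat O|\le I$, this bounds the right side of \req{diff} by $CY(|z|+\sup_{g\le f}|\Psi|)$. For $y_0$ small it follows first that $\sup_{g\le f}|\Psi|\le4|z|$, and then that
\beq
|\Psi-\kappa z|\le|z|/20 .
\label{psi}
\eeq

Equation \req{volterra} at $k=0$ gives $\Phi_0\ge1-\kappa$. Since ${\rm Re}\,z\ge0$ and $|z|\le2$,
\[
\sqrt2\,|\Phi_0+\kappa z|\ge\Phi_0+\kappa|z|\ge\Phi_0/2+|z|/4 .
\]
Combining this with \req{psi}, we arrive at the infrared bound
\beq
|\hat G(k)|\le\frac{C}{1/\chi+|z|}.
\label{IR}
\eeq

The overlap is controlled in turn by $G$. A graft at site $x'$ raises $a(x)$ by at most $a'(x-x')$, so
\[
\partial_fR(y,x)\le\sum_{x'}\rho(x')\left[R(y-x',x-x')+R(y-x',x)+R(y,x-x')\right].
\]
The three terms are commuting convolutions with nonnegative kernels. By \req{hier}, each of them integrates to a convolution with $G$. At $f=0$ we have $a=\delta+E$. Setting $H=G*(\delta+E)$, we obtain an analog of the tree-graph inequality of percolation \cite{AN}:
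\beq
R(y,x)\le\sum_{x'}G(x')H(y-x')H(x-x') .
\label{tree}
\eeq
Similarly, $\partial_f\rho\le\rho*\rho$ gives $b\le\rho\le H$. Inserting both bounds in \req{overlap} yields
\beq
O\le G*J,\qquad J(x)=H(x)\,(H*H)(x)/M .
\label{J}
\eeq

It remains to evaluate this diagram uniformly in $d$. Let $\int_k$ denote the average over $[-\pi,\pi]^d$. For $r\le1/3$, the fraction of wave vectors with $|z|\le r$ is at most
\beq
Cd^{-2}r^{5/2}.
\label{ball}
\eeq
Indeed, by \req{symbol} these vectors lie in the ball $|k|^2\le\pi^2dr/2$. Its volume fraction is at most $(\pi er/4)^{d/2}$, and $\pi e/12<1$, so \req{ball} holds for $d\ge5$. For $d=4$, Eq.~\req{symbol} confines $\bar k$ to an interval of length $Cr$ and $k_\perp$ to a three-dimensional ball of radius $Cr^{1/2}$. This again gives \req{ball}, and it is here that the preferred direction saves one dimension.

By \req{IR}, $|\hat H|\le C(1+|\hat E|)/(1/\chi+|z|)$. In the region $|z|>1/3$ we use $\int_k|\hat E|^4\le2d^2$. In the region $|z|\le1/3$ we use $|\hat E|\le d$ and sum \req{ball} over dyadic shells. The result is
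\beq
\int_k|\hat H|^2\le Cd,\qquad \int_k|\hat H|^3\le Cd^{3/2}\chi^{1/2}.
\label{integrals}
\eeq
The first integral bounds $\max_x(H*H)(x)$, and the second bounds $M[J]_0$. In addition, $[H]_2\le Cd\chi^3$ by \req{conv} and \req{moments}. The Cauchy-Schwarz inequality then gives
\[
M[J]_1\le\left(M[J]_0\,[H]_2\max_x(H*H)\right)^{1/2}\le C(d\chi)^{7/4}.
\]
Using \req{J}, \req{conv} and \req{moments}, we conclude that
\beq
I\le\frac{C(d\chi)^{3/2}}M,\qquad
\frac{[O]_1}{\chi}\le4\chi[J]_0+[J]_1\le\frac{C(d\chi)^{7/4}}M .
\label{Ibound}
\eeq
Finally, \req{ratio} and \req{rule} with $p=-1/4$ give
\beq
Y(f)\le\frac{Cd^{3/4}}M\int_0^f\chi^{3/4}\,\dd g\le\frac{C}{Md^{1/4}} .
\label{close}
\eeq
Choose $K$ so that the right side is at most $y_0/2$ whenever $Md^{1/4}\ge K$. The continuous function $Y$ starts from zero and cannot take a value in $(y_0/2,y_0]$. Hence $Y\le y_0/2$ throughout, and the bounds \req{ratio}--\req{close} hold for all $f<f_c$.

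The exponents now follow, with constants that may again depend on $d$ and $M$. By \req{means} and \req{ratio}, $\bar b/\chi$ decreases to a limit between $d/2$ and $d$. By \req{Ibound}, $I/m^2\to0$, so $\partial_f(1/m)\to-1$ and $m\Delta\to1$. Thus $\chi\Delta$ converges to a positive constant, and
\beq
\gamma=1 .
\eeq

For the tails we follow Ref.~\cite{Hut}. Take $f_2=f_c$ and $f_1=f_c-s^{-1/2}$ in \req{entropy}, with $F$ the indicator of $S>s$. Markov's inequality gives
\[
P_{f_c}(S>s)\le C\chi(f_1)/s\le Cs^{-1/2}.
\]
Since $V\le1+dS$ and $V$ increases with $f$, the same bound holds for $V$ at every $f\le f_c$. For a small constant $\eta$, avalanches with $V\le\eta\chi^2$ therefore contribute at most $C\sqrt\eta\,\chi\le m/2$ to $m$. Summing \req{tree} gives $\avg{V^2}\le(d+1)^2\chi^3$. By Cauchy-Schwarz,
\[
P_f(V>\eta\chi^2)\ge\frac{m^2}{4\avg{V^2}}\ge\frac c\chi .
\]
Choosing $f$ so that $\eta\chi^2=s$, we get $P_{f_c}(V>s)\ge cs^{-1/2}$. The same lower bound follows for $S$, because $V>1+ds$ implies $S>s$. This proves the first part of \req{res3}. It also shows that, among critical avalanches lasting longer than $s$, a fraction bounded away from zero has volume at least $s$. In this sense
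\beq
\tau=3/2,\qquad\mu=1 .
\eeq

Above $f_c$, take $f_1=f_c-\epsilon$ and $f_2=f_c+\epsilon$ in \req{entropy}, with $F$ the indicator of an infinite avalanche. This gives $p_\infty(f_c+\epsilon)\le C\epsilon$. Conversely, the lower bound on the tail of $V$ gives $u(f_c,h)\ge c\sqrt h$ for small $h$. Equation \req{HJ} with $\sqrt h=c\epsilon/4$ then yields $p_\infty(f_c+\epsilon)\ge c^2\epsilon/8$. Hence $\beta=1$, and {\em iii)} is proved.

The shape of the avalanches can be read from \req{psi}. Near $f_c$ we have $1/2\le\kappa\le3$. Let $k\to0$, first along the diagonal and then orthogonally to it. This gives
\beq
\frac1\chi\sum_xn(x)G(x)\asymp\frac1\Delta,\qquad
\frac1\chi\sum_x|x_\perp|^2G(x)\asymp\frac1\Delta .
\eeq
The longitudinal and transverse correlation length exponents are thus $\nu_\parallel=1$ and $\nu_\perp=1/2$.

These results can be compared with Ref.~\cite{MDMZ}. Its two-dimensional Monte Carlo estimate $\gamma=1.35(4)$ lies inside our interval $[7/6,2]$. If one accepts the scaling relation $\gamma=(2-\tau)/(1+\mu-\tau)$ of Ref.~\cite{PMB}, then $\gamma\le2$ becomes $\tau\le2\mu$. The line $\tau=2\mu$, on which the one-dimensional model sits, therefore bounds the exponents in every dimension. In $d=2$ the bound $\gamma\ge7/6$ becomes $7\mu\le5+\tau$. The values $\tau=1.35(1)$ and $\mu=0.83(1)$ reported there satisfy both inequalities.

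In summary, the anisotropic BS model violates the mean-field law $\chi\asymp1/\Delta$ in two and three dimensions, for any finite number of traits. It has mean-field exponents for $d\ge4$ as soon as $Md^{1/4}\ge K$. For all $M\ge K$ its upper critical dimension is therefore three. For $M=1$ the exponents are determined exactly for all $d\ge K^4$. We have not evaluated $K$, and finitely many pairs with $d\ge4$ remain open, among them $M=1$ in moderate dimensions. We do not claim that the powers $7/6$ and $1/4$ are optimal, and we have not proved that $\gamma=1$ in $d=3$. Table 1 collects the results for the mean duration.

\begin{table}
\begin{tabular}{ccc}
Dimension & Mean duration & Range of validity\\ \hline
$d=1$ & $\gamma=2$ & $M=1$, Refs.~\cite{MDMZ,H1}\\
$d=2$ & $c\Delta^{-7/6}\le\chi\le C\Delta^{-2}$ & all $M$\\
$d=3$ & $c\Delta^{-1}|\ln\Delta|^{1/4}\le\chi\le C\Delta^{-2}$ & all $M$\\
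$d\ge4$ & $\chi\Delta\to$ const & $Md^{1/4}\ge K$
\end{tabular}
\caption{Divergence of the mean avalanche duration as $\Delta=f_c-f\to0$. In the last row one also has $\tau=3/2$, $\mu=\beta=\nu_\parallel=1$ and $\nu_\perp=1/2$.}
\end{table}

\end{document}
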